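\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\begin{document}

\title{\Large\textbf{Planar maximisers of the lowest eigenvalue of the attractive Robin Laplacian are discs or annuli}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We maximise the lowest Robin eigenvalue with a negative boundary parameter over all planar Lipschitz domains of a given area. The disc was recently shown to be optimal exactly up to a critical coupling. We prove that beyond this coupling a maximiser exists and that every maximiser is an annulus, as conjectured by Antunes, Freitas and Krej\v{c}i\v{r}\'{\i}k. The proof uses a non-asymptotic version of the one-dimensional reduction for narrow strips with combined boundary conditions, in which the curvature acts as a potential.
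\bigskip
\begin{itemize}
\item[\textbf{MSC\,2020:}] 35P15; 49Q10; 49R05; 53A04.
\item[\textbf{Keywords:}] Robin Laplacian; Bareket's problem; annulus; dimension reduction; parallel coordinates; curvature.
\end{itemize}
\end{abstract}

\section{Introduction}

Let $\Omega\subset\Real^2$ be a \emph{domain}, by which we mean a bounded connected open set with Lipschitz boundary. For $\beta>0$, the lowest eigenvalue of the Laplacian in~$\Omega$ with the attractive boundary condition $\partial\psi/\partial n=\beta\psi$, where $n$ is the outer normal, is
\begin{equation}\label{Rayleigh}
 \lambda_\beta(\Omega):=\min_{0\ne\psi\in W^{1,2}(\Omega)}
 \frac{\int_\Omega|\nabla\psi|^2-\beta\int_{\partial\Omega}\psi^2}{\int_\Omega\psi^2}\,.
\end{equation}
For $0<\rho<R$ we write $A_{\rho,R}:=\{\rho<|x|<R\}$, and $A_{0,R}$ stands for the disc of radius~$R$. An \emph{annulus} is a translate of $A_{\rho,R}$ with $\rho>0$.

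We want to maximise $\lambda_\beta(\Omega)$ at a fixed area, which by scaling may be taken equal to~$\pi$. Our main result identifies the optimal shape.

\begin{Theorem}\label{Thm.main}
Let $\beta\geq4$. The supremum of $\lambda_\beta$ over all domains of area~$\pi$ is attained, and every maximiser is a disc or an annulus.
\end{Theorem}

The problem goes back to Bareket~\cite{B}, who conjectured in 1977 that the disc is optimal for every~$\beta$. The disc is indeed a local maximiser~\cite{FNT}. However, Freitas and Krej\v{c}i\v{r}\'{\i}k~\cite{FK} proved that, while it is optimal for small~$\beta$, annuli do better for large~$\beta$. Supported by numerical experiments, Antunes, Freitas and Krej\v{c}i\v{r}\'{\i}k~\cite{AFK} then conjectured that the maximiser is the disc up to a critical coupling and an annulus beyond it.

The closest earlier result is the computer-assisted theorem in the recent preprint of Dai, Sun and Zhang~\cite{DSZ}. It provides a number $\beta_c\approx4.1115$ with the following properties, among domains of area~$\pi$:
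\begin{enumerate}
\item[(a)] the disc is the unique maximiser for $0<\beta<\beta_c$;
\item[(b)] an annulus ties with the disc at $\beta=\beta_c$ and beats it for every $\beta>\beta_c$.
\end{enumerate}
This leaves open the existence and the shape of the maximisers for $\beta>\beta_c$. As $\beta_c>4$, the two results together give the conjectured shapes at every coupling.

\begin{Corollary}\label{Cor}
For every $\beta>0$, maximisers of area~$\pi$ exist and are radially symmetric. They are discs if $\beta<\beta_c$ and annuli if $\beta>\beta_c$.
\end{Corollary}

This corollary is the only place where~\cite{DSZ} is used. For the different problem with fixed perimeter, where the ball is always optimal, see \cite{AFK,BFNT,Z}. For convex sets of fixed volume at weak coupling in any dimension, see~\cite{GKP}.

Our approach starts from Krej\v{c}i\v{r}\'{\i}k's study~\cite{K} of a strip of small width~$\eps$ along a curve of curvature~$\kappa$, with a Dirichlet condition on one side and a Neumann condition on the other. There the transverse ground state is multiplied by an arbitrary longitudinal amplitude, and this leads to the operator $-d^2/ds^2+\kappa/\eps$. The curvature enters \emph{linearly}, so the energy can be lowered by shifting the amplitude to the places where the curvature is favourable. Robin problems at strong coupling behave in the same way~\cite{PP}.

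By contrast, the method of parallel coordinates~\cite{PW}, on which~\cite{FK} is based, uses a constant amplitude and sees only the total curvature~$2\pi$. When a domain is compared with an annulus, this produces a multiple of the isoperimetric deficit which may have the wrong sign. We compensate for it by letting the amplitude vary. Since our strips need not be narrow, we first establish a one-dimensional upper bound which is valid past the cut locus. We then take the amplitude to be a function of the inner distance from a suitable point. The outcome is the following comparison, from which Theorem~\ref{Thm.main} follows.

\begin{Theorem}\label{Thm.stronger}
Let $D$ be the simply connected domain obtained by filling in the holes of a domain~$\Omega$. Define $R>\rho\geq0$ by $|D|=\pi R^2$ and $|\Omega|=\pi(R^2-\rho^2)$. If $\beta R\geq4$, then
$$
 \lambda_\beta(\Omega)\leq\lambda_\beta(A_{\rho,R})\,,
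$$
with equality only if $\Omega$ is a translate of $A_{\rho,R}$.
\end{Theorem}

Section~\ref{Sec.reduction} contains the one-dimensional reduction and the geometric estimates. The theorems are proved in Section~\ref{Sec.comparison}, and Section~\ref{Sec.end} comments on related problems.

\section{Reduction to the boundary curve}\label{Sec.reduction}

The scaling $\lambda_{\beta/k}(k\Omega)=k^{-2}\lambda_\beta(\Omega)$ preserves $\beta R$. Hence we assume from now on that
$$
 \lambda_\beta(A_{\rho,R})=-1\,,\qquad\beta R\geq4\,.
$$

\subsection{The transverse profile}

The positive eigenfunction of $A_{\rho,R}$ is radial and solves $(rg')'=rg$. It has a single critical radius~$r_0$, where $\rho<r_0<R$ for an annulus and $r_0=0$ for the disc. Let $g$ be the solution on $[r_0,\infty)$ with $g(r_0)=1$ and $g'(r_0)=0$, and \emph{extend it by the constant~$1$} to $(-\infty,r_0]$. The function $q:=g'/g$ satisfies
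\begin{equation}\label{Riccati}
 q'=1-q^2-q/r\quad(r>r_0)\,,\qquad q(R)=\beta\,.
\end{equation}
Put $e:=g'^2+g^2-1\geq0$, and let $M$ be the convex function with $M''=e$ which vanishes on $(-\infty,r_0]$. We also set
$$
 W:=M'-\beta g^2,\qquad P:=g^2-g'^2-1,\qquad a:=M'-gg',\qquad \ell:=\frac{ra}{M}\,.
$$
For $r>r_0$, differentiation gives $P'=2g'^2/r$ and then
\begin{equation}\label{identities}
\begin{aligned}
 M'&=rP\,, & ra&=M-\tfrac12(r^2-r_0^2)\,, & a'&=P-1-a/r\,,\\
 g^2q'&=1+a/r\,, & W&=a+g^2(q-\beta)\,, & W'&=P+2q(W-a)\,.
\end{aligned}
\end{equation}
We abbreviate $a_R:=a(R)=W(R)$.

\begin{Lemma}\label{Lem.profile}
The following statements hold on $(r_0,\infty)$.
\begin{enumerate}
\item[\emph{(i)}] $0<q<1$ and $q''<0<q'$.
\item[\emph{(ii)}] The functions $M/r^4$ and $\ell$ are non-decreasing, and $\ell<1$. Wherever $\ell\geq0$,
$$
 \frac{a}{rP}\leq\frac{\ell}{4}\,,\qquad\frac1P\leq\frac{1-\ell}{2}\,.
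$$
\item[\emph{(iii)}] $M'\geq1.7\,M$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Clearly $q>0$, and $q''<0<q'$ just to the right of~$r_0$. By~\eqref{Riccati}, $q''=q/r^2>0$ at any zero of~$q'$, and $q'''=-2q'^2-4qq'/r$ at any zero of~$q''$. Thus neither $q'$ nor $q''$ has a first zero. Finally, $q'>0$ forces $q<1$.

(ii) From $rg'=\int_{r_0}^r xg(x)\,dx\leq r^2g/2$ we see that $g'/r$ is non-decreasing. Since $dP/d(r^2)=(g'/r)^2$, the function $P$ is convex in~$r^2$. It vanishes at~$r_0$, so
$$
 M=\tfrac12\int_{r_0^2}^{r^2} P\,d(r^2)\leq\tfrac14(r^2-r_0^2)P\,.
$$
All the claims follow from this, because $M'=rP$ and $1-\ell=(r^2-r_0^2)/(2M)$.

(iii) We have $e''=4g'^2+4g^2-8gg'/r+6g'^2/r^2$. Minimising over the value of~$g$ gives
$$
 e''-2.89\,e\geq2.89-(8.42-1.11\,r^2)\,(g'/r)^2 .
$$
In terms of modified Bessel functions, $g=r_0K_1(r_0)I_0+r_0I_1(r_0)K_0$, or $g=I_0$ if $r_0=0$. As $r_0K_1(r_0)\leq1$, this yields $g'\leq I_1(r)\leq\frac r2\exp(r^2/8)$. Moreover,
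$$
 \max_r\ \tfrac14(8.42-1.11\,r^2)\exp(r^2/4)\leq1.11\exp(0.9)<2.89\,.
$$
Hence $e''\geq2.89\,e$. Two integrations give $M''\geq2.89\,M$, and therefore $M'^2\geq2.89\,M^2$.
\end{proof}

The inequality $q'(R)>0$ reads $R^2>(\beta R)^2+\beta R$. Hence $R^2>20$, so that
\begin{equation}\label{large}
 1.7\,R\geq15/2\,.
\end{equation}
This is our only use of the hypothesis $\beta R\geq4$.

\subsection{Tilted parallel coordinates}

For Lipschitz functions $\psi\geq1$ on~$\overline D$ we introduce
$$
 E[\psi]:=\int_D\big(|\nabla\psi|^2+\psi^2-1\big)-\beta\int_{\partial D}\psi^2 .
$$
In the rest of this section $D$ is smooth and simply connected, $L$ is its perimeter, and $d_D$ is the length of the shortest path in~$\overline D$. The boundary is positively oriented and has curvature~$\kappa$. A dot and the sign $\oint$ denote differentiation and integration with respect to its arc length; thus $\oint\kappa=2\pi$.

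The longitudinal kinetic energy will be expressed through
$$
 N(p):=\sqrt{1-p^2}+p\arcsin p-1\,,\qquad|p|\leq1\,.
$$
Since $N'=\arcsin$, this function is convex and
\begin{equation}\label{N}
 N(p)\geq p^2/2\,,\qquad N(\theta p)\leq\theta^2N(p)\quad(0\leq\theta\leq1)\,.
\end{equation}

The next lemma replaces the effective operator of~\cite{K}, with $M(b)$ in the role of the squared amplitude. For constant~$b$ it is the classical estimate of~\cite{N,PW}.

\begin{Lemma}\label{Lem.tilt}
Let $b:\partial D\to\Real$ be $\frac12$-Lipschitz with respect to~$d_D$, and put
$$
 \tau(x):=\max_{x'\in\partial D}\{b(x')-d_D(x,x')\}\,,\qquad
 c_b:=\frac1{2\pi}\oint(\kappa b-1)\,.
$$
Then
\begin{equation}\label{effective}
 E[g(\tau)]\leq\oint\big\{M'(b)N(\dot b)+W(b)-\kappa M(b)\big\}+2\pi M(c_b)\,.
\end{equation}
\end{Lemma}

\begin{proof}
\emph{Step 1: the function~$\tau$.}
It is $1$-Lipschitz for~$d_D$ and equals~$b$ on~$\partial D$. A shortest path from $x\in D$ to a maximising point~$x'$ cannot meet $\partial D$ earlier, for the earlier point would give a larger value. The path is therefore a segment, along which $\tau$ grows at unit speed. It follows that $|\nabla\tau|=1$ almost everywhere, and so
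$$
 E[g(\tau)]=\int_De(\tau)-\beta\oint g(b)^2 .
$$
Let $x_1$ be the point of the segment at distance $\frac12\dist(x,\partial D)$ from~$x$. The function $\tau(x_1)-|\cdot-x_1|$ touches $\tau$ from below at~$x$. Hence $\tau$ is locally semiconvex.

Mollifying $b$ in the arc length, we may assume that it is smooth and $\frac34$-Lipschitz for~$d_D$; both sides of~\eqref{effective} pass to the limit. Then $|x-x'|\leq7\dist(x,\partial D)$. By the first-order condition at~$x'$, the segment makes the angle $\phi:=\arcsin\dot b$ with the outer normal. These transversal segments define smooth coordinates near~$\partial D$. Thus $\tau$ is smooth there, and $\partial\tau/\partial n=\cos\phi$.

\emph{Step 2: smoothing.}
Mollify $\tau$ at scale $1/j$ with a standard kernel that is positive in the unit disc. Glue the result to~$\tau$ by a fixed cut-off inside the collar where $\tau$ is smooth. The resulting smooth functions $\tau_j$ equal $\tau$ near~$\partial D$ and converge to it uniformly. Their gradients are bounded and converge almost everywhere. Their Hessians are bounded from below and converge almost everywhere to the Alexandrov Hessian of~$\tau$ (see \cite[Ch.~6]{EG}). The latter annihilates $\nabla\tau$, because $|\nabla\tau|=1$. With $\nu_j:=\nabla\tau_j/|\nabla\tau_j|$, dominated convergence gives
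\begin{equation}\label{normal}
 \int_{\{\nabla\tau_j\ne0\}}\big(\nabla^2\tau_j(\nu_j,\nu_j)\big)_-\to0\,.
\end{equation}

For large~$j$, the function $\tau_j$ has no interior local maximum. Indeed, such maxima~$x_j$ would stay away from~$\partial D$. A subsequence of $j[\tau(x_j+\cdot/j)-\tau(x_j)]$ would converge to a convex function whose gradient has length one almost everywhere. Since $\Delta\tau_j(x_j)\leq0$, this limit would be affine in the unit disc. Then $|\nabla\tau_j(x_j)|\to1$, a contradiction.

\emph{Step 3: level curves.}
Let $c>c_j:=\min\tau_j$ be a regular value of $\tau_j$ and of~$b$. The set $\{\tau_j\leq c\}$ is non-empty and, by Step~2, has no holes. Its Euler characteristic is therefore at least one. Its corners lie at the points of $\partial D$ where $b=c$, and their exterior angles are~$|\phi|$. By the Gauss--Bonnet formula, the total curvature of the level curve $\{\tau_j=c\}$ is at least
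$$
 \oint_{\{b>c\}}\kappa-\sum_{\{b=c\}}|\phi|\,.
$$
Put $\tilde M(r):=M(r)-M(c_j)-M'(c_j)(r-c_j)$, so that $\tilde M'(\tau_j)\geq0$. The Laplacian of $\tau_j$ vanishes almost everywhere on the critical set. Elsewhere it is the sum of $\nabla^2\tau_j(\nu_j,\nu_j)$ and of $|\nabla\tau_j|$ times the curvature of the level curve. The coarea formula and~\eqref{normal} yield
$$
 \int_D\tilde M'(\tau_j)\Delta\tau_j\geq\oint\big\{\kappa\tilde M(b)-\tilde M'(b)\,\phi\sin\phi\big\}-o(1)\,.
$$
Integrating by parts and using $\cos\phi+\phi\sin\phi=1+N(\dot b)$, we obtain
\begin{align*}
 \int_De(\tau_j)|\nabla\tau_j|^2
 &\leq\oint\big\{\tilde M'(b)(1+N(\dot b))-\kappa\tilde M(b)\big\}+o(1)\\
 &\leq\oint\big\{M'(b)(1+N(\dot b))-\kappa M(b)\big\}\\
 &\qquad+2\pi\big[M(c_j)+M'(c_j)(c_b-c_j)\big]+o(1)\,.
\end{align*}
By convexity, the square bracket is at most $M(c_b)$. It remains to let $j\to\infty$.
\end{proof}

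\subsection{Weighted total curvature}

Given $y\in D$, set
$$
 u:=d_D(y,\cdot)\,,\qquad u_-:=\min_{\partial D}u=\dist(y,\partial D)\,,\qquad u_+:=\max_{\partial D}u\,.
$$
A comparison of areas shows that $u_-\leq R\leq u_+$. We select $y$ by adapting Bonnesen's minimal annulus~\cite{Bo} to the inner distance.

\begin{Lemma}\label{Lem.centre}
The point $y$ can be chosen so that $u$ takes the values $u_-,u_+,u_-,u_+$ at four points of $\partial D$ in cyclic order.
\end{Lemma}

\begin{proof}
Minimise $u_+-u_-$ over $y\in\overline D$. Moving $y$ from the boundary a little along the inner normal does not increase this quantity, so there is a minimiser in~$D$. We may assume that $u_+>u_-$.

Let $S_\pm$ be the compact sets of initial directions of the shortest paths from~$y$ to the boundary points where $u=u_\pm$. They are disjoint, since a shortest path which hits $\partial D$ orthogonally ends there. If $y$ is displaced by~$t\xi$ with $t>0$, then $u_+-u_-$ changes by at most
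$$
 t\Big(\max_{\omega\in S_-}\xi\cdot\omega-\min_{\omega\in S_+}\xi\cdot\omega\Big)+o(t)\,.
$$
If $S_+$ were contained in a single arc of the complement of~$S_-$, the midpoint $\xi$ of that arc would make the bracket negative. Hence two directions of $S_-$ separate two directions of~$S_+$. The two corresponding segments of length $u_-$ cut $D$ in two. The two paths of length $u_+$ start on different sides of this cut and cannot return to it.
\end{proof}

The following estimates are relatives of Minkowski's integral formula and of Chakerian's bound~\cite{C} for the length of a curve by its total curvature. The inner distance allows us to keep the sign of~$\kappa$ without assuming convexity.

\begin{Lemma}\label{Lem.curvature}
Let $F$ and $B$ be non-decreasing, locally Lipschitz functions on $[0,\infty)$. Suppose that $F''\leq\Lambda$ in the sense of distributions and that $B'\leq\eps$ on $[0,u_+]$. Then, with $F'$ denoting the right derivative,
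\begin{align}
 \oint\kappa F(u)&\geq2\pi F(0)-\Lambda|D|+\oint F'(u)\big(1+N(\dot u)\big)\,,\label{curv.lower}\\
 \oint\kappa B(u)&\leq2\pi B(u_-)+2\eps\,(L-2\pi u_-)\,.\label{curv.upper}
\end{align}
\end{Lemma}

\begin{proof}
We may take $B$ constant on $[0,u_-]$. By one-sided mollification, we may also take $F$ and $B$ smooth.

Let $v$ be the inner distance from $y$ in the $\delta$-neighbourhood $D^\delta$ of~$D$. For small~$\delta$ this neighbourhood is a smooth Jordan domain. We have $v\leq u$, and $v\to u$ uniformly on $\overline D$ as $\delta\to0$. A closed Jordan domain with its inner metric is a CAT(0) space~\cite{Bi}, so $v$ is locally convex. Being a distance function, it is also locally semiconcave in $D^\delta\setminus\{y\}$. Hence it is $C^{1,1}_{\rm loc}$ there, with $\nabla v=(\cos\theta,\sin\theta)$ and $\Delta v\geq0$. On the disc of radius $u_-$ about~$y$ it equals $|x-y|$.

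Let $\alpha$ be the angle from $n$ to $\nabla v$ on $\partial D$, so that $\dot v=\sin\alpha$. Traced backwards, a shortest path is straight until it reaches $y$ or touches $\partial D^\delta$ tangentially. Therefore $|\alpha|\leq\pi/2+o(1)$ as $\delta\to0$. In particular, $\alpha$ is single-valued, and $\dot\theta=\kappa+\dot\alpha$.

We have $dv\wedge d\theta=\Delta v\,dx_1\wedge dx_2$. For a smooth function~$G$, apply Stokes' formula to $G(v)\,d\theta$ on $D$ minus a shrinking disc about~$y$. After an integration by parts along $\partial D$, it gives
$$
 \oint\kappa\,G(v)=2\pi G(0)+\int_DG'(v)\Delta v+\oint G'(v)\,\alpha\sin\alpha\,.
$$
For $G=F$, the middle term equals $\oint F'(v)\cos\alpha-\int_DF''(v)$, while $\cos\alpha+\alpha\sin\alpha=1+N(\dot v)+o(1)$. Letting $\delta\to0$ and using the convexity of~$N$, we obtain~\eqref{curv.lower}.

For $G=B$, the middle term is at most $\eps J$, where
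$$
 J:=\int_{D\cap\{|x-y|>u_-\}}\Delta v=\oint\cos\alpha-2\pi u_-\geq0\,.
$$
Since $0\leq\alpha\sin\alpha\leq2(1-\cos\alpha)$, the last term is at most $2\eps(L-2\pi u_--J)$. This proves~\eqref{curv.upper}.
\end{proof}

\section{Comparison with the annulus}\label{Sec.comparison}

The circle of radius $r_0$ splits the annulus into two Neumann--Robin strips, as in Hersch's method of the effectless cut~\cite{H}. We transplant the outer strip to the outer boundary of~$\Omega$ and the inner one to the holes. The first task is the main one.

\begin{Proposition}\label{Prop.outer}
Let $D$ be a simply connected domain of area $\pi R^2$ and inradius~$r_D$. There is a Lipschitz function $\psi_0\geq1$ on $\overline D$ such that
\begin{equation}\label{outer}
 E[\psi_0]\leq-\pi(R^2-r_0^2)-\frac{\max\{a_R,0\}}{200R}\,(R-r_D)^2 .
\end{equation}
If $a_R\leq0$ or $D$ is a disc, one can take $\psi_0=g(R-\dist(\cdot,\partial D))$.
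\end{Proposition}

\subsection{A bound for the effective potential}

\begin{Lemma}\label{Lem.W}
Let $a_R>0$. For all $r>r_0$,
$$
 W(r)\leq a_R\max\{z(r),0\}^2,\qquad\mbox{where}\quad z(r):=1+\frac{M(r)-M(R)}{2a_RR}\,.
$$
\end{Lemma}

\begin{proof}
We use~\eqref{identities} and Lemma~\ref{Lem.profile} throughout. If $r\geq R$, then $a\geq0$, that is, $gg'\leq M'$. By the concavity of~$q$ and the convexity of~$M$,
$$
 \frac{dW}{dM}=\frac1r+\frac{2gg'}{M'}(q-\beta)\leq\frac1R+\frac{2q'(R)}{M'(R)}\big(M(r)-M(R)\big)\,.
$$
The claim follows by integration, provided that $4R^2aq'/M'\leq1$ at the point~$R$. At that point $g^2\geq gg'=R(P-a/R)$, so $Rq'\leq(1+a/R)/(P-a/R)$. Consequently,
$$
 \frac{4R^2aq'}{M'}=4\ell\,Rq'\,\frac M{M'}\leq\frac{\ell(2-\ell)}{1-\ell/4}\cdot\frac1{1.7}<1\,.
$$

If $r<R$, then $W\leq a$. It is thus enough to consider the interval on which $a>0$. Fix $r$ in it and write $\ell=\ell(r)$ and $\eta=1-z(r)$. On $[r,R]$ we have $a'\geq(\frac12+\frac\ell4)M'/R$, whence
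$$
 a(r)\leq a_R\big(1-(1+\ell/2)\eta\big)\,.
$$
In particular $z(r)>0$. Suppose that $W(r)\geq a_Rz(r)^2$. Since
$$
 z(r)^2\geq\big(1-(1+\ell/2)\eta\big)\big(1-(1-\ell/2)\eta\big)\,,
$$
we get $a-W\leq a(1-\ell/2)\eta$ at~$r$. Using $2a/P=2\ell M/M'\leq2\ell$, we conclude that
$$
 W'\geq P\big(1-\ell(2-\ell)\eta\big)\geq Pz\geq M'z/R=(a_Rz^2)' .
$$
Thus $W-a_Rz^2$ is non-decreasing wherever it is non-negative. As it vanishes at~$R$, it cannot be positive on this interval.
\end{proof}

\subsection{The outer boundary}

We now prove Proposition~\ref{Prop.outer}. Until the last step, $D$ is smooth.

For $b\equiv R$ we have $c_b=R-L/(2\pi)\leq0$ by the isoperimetric inequality. Then \eqref{effective} and~\eqref{identities} give
$$
 E[g(\tau)]\leq a_RL-2\pi M(R)=-\pi(R^2-r_0^2)+a_R(L-2\pi R)\,.
$$
This settles the case $a_R\leq0$ and the case of the disc. From now on let $a_R>0$, put $\Lambda:=a_R/R$, and take $y$ from Lemma~\ref{Lem.centre}.

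\medskip\noindent
\emph{Step 1: parameters.}
For $1\leq m\leq2^{1/3}$, define $h,H\geq0$ and $\sigma$ by
$$
 h^2:=\frac4m-\frac4{m^4}\,,\qquad H^2:=3+m^2-\frac4{m^4}\,,\qquad
 \sigma:=\frac{M(R)}{a_RR}-\frac{1+H^2}{2}\,.
$$
Both $h$ and $H$ increase from zero. We have $h\leq m$ and $h\leq H\leq\sqrt3$. Also $\sigma>(1-H^2)/2$, because $\ell(R)<1$. Direct expansion gives
\begin{gather}
 16t-(t^2+3-H^2)^2=\big[h^2-(t-m)^2\big]\Big[(t+m)^2+\frac4m+\frac4{m^4}\Big],\label{factor}\\
 \tfrac32\,mh^2-H^2=m^{-4}(2-m^3)(m-1)^2(m+2)\geq0\,.\label{hH}
\end{gather}
Taking $t=1$ in~\eqref{factor} shows that $m-h\leq1$.

Let $\sigma_0:=8/225$. We fix $m$ as the smallest value for which one of the following occurs:
$$
 \mbox{(A)}\ \ 2hR=u_+-u_-\,,\qquad
 \mbox{(B)}\ \ m=2^{1/3},\qquad
 \mbox{(C)}\ \ \sigma=\sigma_0\,.
$$
In all cases $\sigma\geq\sigma_0$ and $u_1:=u_+-2hR\geq u_-$. In cases (B) and (C) we have $H^2\geq\frac12$.

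\medskip\noindent
\emph{Step 2: the amplitude.}
For $u\geq u_1$ we set
$$
 F(u):=a_RR\Big(\sigma+\frac{t^2}2\Big),\qquad t:=m+h+\frac{u-u_+}{R}\,,\qquad B:=M^{-1}\circ F\,.
$$
The interval $[u_1,u_+]$ corresponds to $|t-m|\leq h$. We have $F'=a_Rt$, $F''=\Lambda$ and $z(B)=(t^2+3-H^2)/4$. By Lemma~\ref{Lem.W} and~\eqref{factor},
\begin{equation}\label{U}
 F'-W(B)\geq\frac{a_R}{16}\big[h^2-(t-m)^2\big]\Big[(t+m)^2+\frac4m+\frac4{m^4}\Big].
\end{equation}
At $u_1$ we have $z(B)^2=m-h\leq1$, so $B(u_1)\leq R$. Lemma~\ref{Lem.profile}(iii) and~\eqref{large} give $B'\leq2t/\big(15(\sigma+t^2/2)\big)$. Therefore
\begin{equation}\label{slope}
 tB'\leq\frac4{15}\,,\qquad B'\leq\eps:=\frac12\sqrt{\frac{\sigma_0}{\sigma}}\leq\frac12\,.
\end{equation}

We continue $B$ and $F=M(B)$ to $[0,u_1]$ in such a way that, on all of $[0,u_+]$,
\begin{equation}\label{admissible}
 0\leq B'\leq\eps\,,\qquad F'\geq W(B)\,,\qquad F''\leq\Lambda\ \mbox{ in distributions}.
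\end{equation}
The middle inequality is required only on $[u_-,u_+]$.

In cases (A) and (B) we keep the same formula, with $t$ replaced by $\max\{t,0\}$. In case (A) we have $u_1=u_-$ and nothing more needs checking. In case (B) we have $h=m$ and $H^2=3$, so $z(B)=0$ and $W(B)\leq0$ on $[0,u_1]$. In both cases $F(0)\geq a_RR\sigma$.

In case (C) we have $\eps=\frac12$. We continue $B$ backwards as a solution of
$$
 M'(B)B'=Y(B)\,,\qquad Y:=\max\{Y_0,a\}\,,\qquad Y_0:=\sqrt{2\Lambda\max\{M-a_RR\sigma,0\}}\,,
$$
keeping it constant once it reaches a zero of~$Y$. As $Y$ vanishes near~$r_0$, the solution stays above~$r_0$. Then $F'\geq a(B)\geq W(B)$, because $B\leq R$. The computation behind~\eqref{slope} shows that $Y_0/M'\leq\frac12$, and $a/M'\leq\frac14$ by Lemma~\ref{Lem.profile}(ii). Next, $F''=\frac12\,d(Y^2)/dM$ where $Y>0$. This equals $\Lambda$ where $Y=Y_0$, while where $Y=a$ it equals
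$$
 \frac{aa'}{M'}\leq\frac ar=\frac{\ell M}{r^2}\leq\Lambda\,.
$$
Finally, $F'=Y_0(B)$ to the right of~$u_1$, so a possible jump of $F'$ at $u_1$ is downwards. This proves~\eqref{admissible}.

\medskip\noindent
\emph{Step 3: the energy.}
Apply Lemma~\ref{Lem.tilt} with $b:=B(u)$, and put $\psi_0:=g(\tau)$. By~\eqref{N}, $M'(b)N(\dot b)\leq F'B'N(\dot u)$. Hence \eqref{effective} and~\eqref{curv.lower} yield
\begin{equation}\label{master}
 -E[\psi_0]\geq2\pi\big(F(0)-M(c_b)\big)-\pi a_RR+T\,,
\end{equation}
where
$$
 T:=\oint\Big\{F'-W(B)+\tfrac12F'(1-B')\,\dot u^2\Big\}\,.
$$
Both $F'-W(B)$ and $F'(1-B')$ are non-negative. By Lemma~\ref{Lem.centre}, $u$ crosses the interval $[u_1,u_+]$ at least four times along~$\partial D$. The arithmetic-geometric mean inequality thus gives
$$
 T\geq4R\int_{m-h}^{m+h}\sqrt{2\big(F'-W(B)\big)F'(1-B')}\ dt\,.
$$
From~\eqref{slope},
$$
 F'(1-B')\geq\frac{a_Rt}{1+2B'}\geq\frac{a_Rt^2}{t+8/15}\,.
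$$
The function $6m+4/m+4/m^4$ decreases on $[1,2^{1/3}]$ and exceeds $12.3$ at the right end. Since $(t+m)^2\geq6(t+m)-9$, the last bracket in~\eqref{U} is at least $6(t+8/15)$. Using~\eqref{hH}, we arrive at
\begin{equation}\label{gain}
\begin{aligned}
 T&\geq2\sqrt3\,a_RR\int_{m-h}^{m+h}t\sqrt{h^2-(t-m)^2}\,dt\\
 &=\sqrt3\,\pi a_RR\,mh^2\geq\frac2{\sqrt3}\,\pi a_RR\,H^2 .
\end{aligned}
\end{equation}

\medskip\noindent
\emph{Step 4: the constant term.}
We claim that
\begin{equation}\label{constant}
 F(0)-M(c_b)\geq a_RR\,(\sigma-2\sigma_0H^2)\,.
\end{equation}
Put $b_-:=B(u_-)\leq R$ and $\eta:=1-u_-/R\in[0,1]$. By \eqref{curv.upper}, $L\geq2\pi R$ and $B'\leq\eps\leq\frac12$,
$$
 c_b\leq b_--R+2\eps\eta R\,,\qquad B(0)\geq b_--\eps(1-\eta)R\,.
$$
It follows that $c_b\leq\theta B(0)$, where
$$
 \theta:=\frac{2\eps\eta}{1-\eps(1-\eta)}\leq\frac{4\eps\eta}{1+\eta}\leq2\eps\sqrt\eta\leq1\,.
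$$
As $M/r^4$ is non-decreasing,
$$
 M(c_b)\leq\theta^4F(0)\leq(\sigma_0\eta/\sigma)^2F(0)\leq F(0)\,.
$$
In case (C) this proves~\eqref{constant}, whose right-hand side is then non-positive.

In cases (A) and (B) it gives $F(0)-M(c_b)\geq a_RR(\sigma-\sigma_0^2\eta^2/\sigma)$. If $H^2\geq\frac12$, then $\sigma_0^2\eta^2/\sigma\leq\sigma_0\leq2\sigma_0H^2$. If $H^2<\frac12$, we are in case (A), with $\sigma>\frac14$ and $\eta\leq2h\leq2H$. Then $\sigma_0^2\eta^2/\sigma\leq16\sigma_0^2H^2\leq2\sigma_0H^2$. The claim is proved.

By~\eqref{identities},
$$
 2\pi a_RR\sigma-\pi a_RR=\pi(R^2-r_0^2)-\pi a_RRH^2 .
$$
Inserting \eqref{gain} and~\eqref{constant} into~\eqref{master}, we therefore obtain
$$
 -E[\psi_0]\geq\pi(R^2-r_0^2)+\Big(\frac2{\sqrt3}-1-\frac{32}{225}\Big)\pi a_RRH^2 .
$$
The number in parentheses exceeds $1/100$. In each of the three cases $H\geq(R-r_D)/(2R)$, since $u_-\leq r_D\leq R\leq u_+$. This proves~\eqref{outer} for smooth~$D$.

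\medskip\noindent
\emph{Step 5: Lipschitz boundaries.}
Let $f$ be a conformal map of the unit disc onto~$D$, and let $D_k:=f(\{|w|<1-1/k\})$. We apply the smooth case to $D_k$, dilated to have area~$\pi R^2$, and then undo the dilation, whose factor tends to one. By construction, the resulting functions and their gradients are bounded independently of~$k$. A subsequence converges locally uniformly to a Lipschitz function $\psi_0\geq1$, and the integral over the interior is lower semicontinuous.

Since $\partial D$ is rectifiable, $f'$ belongs to the Hardy space~$H^1$. Hence $f'((1-1/k)\,\cdot)$ converges in $L^1$ on the unit circle, and the images of the radii have finite length. Together with the gradient bound, this shows that the boundary integrals converge. The inradii converge too, so \eqref{outer} passes to the limit. \qed

\subsection{The holes}

Recall that $\beta=q(R)<1$. For $p>0$, let $w$ solve
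$$
 w'=w^2-1-w/r\,,\qquad w(p)=\beta\,.
$$
It decreases until it vanishes at some point $r_*(p)>p$. Define $g_p(r):=\exp\int_r^{r_*(p)}w$ on $[p,r_*(p)]$, and $g_p:=1$ beyond. Then $(rg_p')'=rg_p$ on $[p,r_*(p)]$, and the function $e_p:=g_p'^2+g_p^2-1$ is non-increasing. Integration gives
\begin{equation}\label{V}
 2\pi\int_p^\infty e_p\,r\,dr-2\pi p\,\beta g_p(p)^2=-V(p)\,,\qquad V(p):=\pi\big(r_*(p)^2-p^2\big)\,.
\end{equation}
If $\rho>0$, then $r_*(\rho)=r_0$.

In the variable $x=r-p$ the equation reads $w_x=w^2-1-w/(p+x)$, so $r_*(p)-p$ increases with~$p$. In the variable $x=r/p$ it reads $w_x=-p(1-w^2)-w/x$, so $r_*(p)/p$ strictly decreases. Consequently, $V$ is strictly increasing and $V(p)/p^2$ is strictly decreasing.

Let $O_1,\dots,O_k$ be the holes of~$\Omega$, with perimeters $2\pi p_j$ and areas $\pi\rho_j^2$. Then $p_j\geq\rho_j$ and $\sum\rho_j^2=\rho^2$. Hence
\begin{equation}\label{holes}
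 \sum_jV(p_j)\geq\sum_jV(\rho_j)\geq\pi(r_0^2-\rho^2)\,,
\end{equation}
with equality throughout only if there is no hole or a single circular one.

Put $\psi_j:=g_{p_j}(p_j+\dist(\cdot,O_j))$. By Sz.-Nagy's inequality~\cite{N}, the set $\{0<\dist(\cdot,O_j)<t\}$ has area at most $2\pi p_jt+\pi t^2$. Since $e_{p_j}$ is non-increasing, \eqref{V} implies
\begin{equation}\label{inner}
 \int_{\Real^2\setminus O_j}\big(|\nabla\psi_j|^2+\psi_j^2-1\big)-\beta\int_{\partial O_j}\psi_j^2\leq-V(p_j)\,.
\end{equation}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{Thm.stronger}]
We use $\psi:=\max\{\psi_0,\psi_1,\dots,\psi_k\}$ in~\eqref{Rayleigh}. All the densities $|\nabla\psi_j|^2+\psi_j^2-1$ are non-negative, and at almost every point the density of $\psi$ is one of them. Moreover, $\psi\geq\psi_j$ on the boundary. By \eqref{outer}, \eqref{holes} and~\eqref{inner},
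$$
 \int_\Omega\big(|\nabla\psi|^2+\psi^2\big)-\beta\int_{\partial\Omega}\psi^2
 \leq|\Omega|-\pi(R^2-r_0^2)-\pi(r_0^2-\rho^2)=0\,.
$$
Thus $\lambda_\beta(\Omega)\leq-1=\lambda_\beta(A_{\rho,R})$.

Suppose that equality holds. Then $\psi$ is an eigenfunction, so $\Delta\psi=\psi$ in~$\Omega$. The sets $\Omega\cap\{\psi_j>1\}$ are pairwise disjoint, and there is at most one hole, which is circular.

If $a_R>0$, then $r_D=R$ by~\eqref{outer}, so $D$ is a disc. If $a_R\leq0$, then $g(R-\dist(\cdot,\partial D))$ is a smooth solution of $\Delta\psi=\psi$ near~$\partial D$. The inner parallel curves at small distance~$t$ are then smooth, closed and of constant curvature $1/(R-t)$. Again $D$ is a disc, and we centre it at the origin.

Finally, suppose that there is a hole with centre $x_1\ne0$. Then $\psi=1$ on the non-empty open set $\{|x|<r_0<|x-x_1|\}\subset\Omega$, which contradicts $\Delta\psi=\psi$.
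\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm.main}]
We return to the original scale. If $|\Omega|=\pi$, then $R\geq1$, so Theorem~\ref{Thm.stronger} applies whenever $\beta\geq4$. It remains to see that $\rho\mapsto\lambda_\beta(A_{\rho,\sqrt{1+\rho^2}})$ attains its supremum on $[0,\infty)$. This function is upper semicontinuous, being the infimum of the Rayleigh quotients of smooth positive functions on~$\Real^2$. The constant trial function shows that it tends to $-\infty$ as $\rho\to\infty$.
\end{proof}

\section{Possible extensions}\label{Sec.end}

\subsection{Neumann conditions on the holes}

Proposition~\ref{Prop.outer} holds for any $0\leq r_0<R$ with $\beta=q(R)$ and $\beta R\geq4$. Keep the Robin condition on $\partial D$ and impose the Neumann condition on the holes. Taking $r_0=\rho$ and using $\psi_0$ alone as the trial function, we find that the inequality of Theorem~\ref{Thm.stronger} also holds for this combination of boundary conditions.

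\subsection{Weak coupling and the optimal radii}

The threshold $4$ comes from our estimates, and we have not proved Theorem~\ref{Thm.stronger} for all $\beta R<4$. This does not affect Corollary~\ref{Cor}. For $\beta>\beta_c$, the optimal radii are now determined by a one-variable maximisation involving Bessel functions. We do not address their uniqueness or their monotonicity in~$\beta$.

\subsection{Higher dimensions}

The corresponding conjecture in higher dimensions, that the maximisers are balls or spherical shells, is not settled here. Lemmata \ref{Lem.tilt}--\ref{Lem.curvature} depend on the Gauss--Bonnet formula, the cyclic order of the boundary and the non-positive curvature of the inner metric. Each of these would need a substitute.

\end{document}
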